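\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{conj}{Conjecture}
\def\Z{\mathbb{Z}} \def\R{\mathbb{R}} \def\E{\mathbb{E}} \def\ee{\mathbf{e}}
\def\Enc{\mathrm{Enc}} \def\maj{\mathrm{maj}} \def\Rec{\mathrm{Rec}}

\title{Equilibria Beyond Grover Search: A Nearly Tight Bound\\
for the Quantum Communication Complexity of Nash Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Two players who hold the payoff matrices of an $N\times N$ game can maximize their total payoff with $\tilde O(N)$ qubits of communication. Classically this takes $\Omega(N^2)$ bits, and G\"o\"os and Rubinstein proved that an approximate Nash equilibrium takes $N^{2-o(1)}$ bits.
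\begin{center}\emph{Does quantum communication also speed up the search for an equilibrium?}\end{center}
We show that it gives essentially no speedup. For every $\delta>0$ there is a constant $\epsilon>0$ such that finding an $\epsilon$-Nash equilibrium requires $N^{2-\delta}$ qubits, even with unlimited entanglement and interaction. For $k$ players the bound is $N^{k-\delta}$. The same bound holds for classical randomized protocols in the number-on-the-forehead model, where each party sees all payoff tables but one. The main tool is a table of nested, secret-shared linked lists. It can be decoded by path following, yet it hides its content from bounded polynomials of nearly linear degree.
\end{abstract}

\section*{Prologue}
\begin{quotation}
\noindent Scene 1: \emph{Two firms are about to merge. Each has a private table of its profits under $N\times N$ joint plans, and they hire you to find the most profitable plan. You connect their offices by a quantum link and run Grover's search across it. After about $N$ short messages you have the answer.}

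\medskip
\noindent Scene 2: \emph{The merger is off. The same firms, with the same tables, now want randomized plans from which neither gains much by deviating. You are optimistic: an answer always exists, it is short, and each firm can check its own half. You switch the link on again. How long will it stay on?}
\end{quotation}

\section{Introduction}

Randomization speeds up local search \cite{Ald}. Chen and Teng \cite{CT} showed that it does not speed up the search for a Brouwer fixed point on the grid $[n]^d$, for fixed $d$. Their result places fixed points strictly between local and global optima, and they expected a similar gap from local search for quantum algorithms. Chen, Sun and Teng \cite{CST} established such a gap. However, quantum algorithms do help on the grid: a fixed point is one of $n^d$ candidates, so Grover's search finds it with $O(n^{d/2})$ queries.

These works were motivated by Nash equilibria, for which a natural resource is communication. Each player knows only her own payoffs, and a communication lower bound limits every process by which the players might reach an equilibrium \cite{CS,HM}. For two players with $N$ actions each and a small constant $\epsilon$, Babichenko and Rubinstein \cite{BR} proved a randomized lower bound of $N^{\Omega(1)}$. G\"o\"os and Rubinstein \cite{GR} improved it to $N^{2-o(1)}$. So randomization does not help here either.

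There are reasons to hope for more from quantum information. Distributed Grover search \cite{BCW} gives a quadratic saving for global optimization. Quantum query algorithms give quadratic savings for zero-sum games \cite{AG} and for correlated equilibria \cite{LWZ}. Even the hard games of \cite{GR} are built on an End-of-Line problem that Grover's search solves quadratically faster.

\begin{center}\emph{Is there a Grover speedup for Nash equilibria?}\end{center}

\subsection*{Our Main Result}

We prove that for every $k\ge2$ and $\delta>0$ there is a constant $\epsilon>0$ for which finding an $\epsilon$-Nash equilibrium of a $k$-player, $N$-action game needs $N^{k-\delta}$ communication. Sending a whole payoff table costs $O(N^k)$. The lower bound holds in two models:
\begin{itemize}
\item quantum communication, with prior entanglement and any number of rounds;
\item randomized number-on-the-forehead communication, in which each of $k$ parties sees $k-1$ of the payoff tables.
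\end{itemize}
It holds for every constant success probability, and even if only the first player's strategy has to be found. In the same games, an action profile of maximum total payoff can be found with $O(N^{k/2}\log N)$ qubits \cite{BCW}. The order that Chen and Teng found on the grid is therefore reversed:

\begin{center}\emph{For quantum players, an equilibrium is almost quadratically harder to find\\ than a global optimum.}\end{center}

Our $\epsilon$ depends on $\delta$. Thus one fixed $\epsilon$ gives $N^{1.99}$ for two players, and any $\epsilon(N)\to0$ gives $N^{2-o(1)}$. We do not obtain $N^{2-o(1)}$ for a fixed $\epsilon$, as \cite{GR} do for classical protocols.

\subsection*{Related Work and Technical Contributions}

The proof in \cite{GR} uses critical block sensitivity \cite{HN,GP}, which rests on a reduction from set disjointness. Disjointness has $O(\sqrt n)$-qubit protocols \cite{AA}, and the multiparty bound for it \cite{She14} is also a square root. So this route stops at $N^{k/2}$ in both of our models. We know of no earlier bound beyond that point.

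We use the polynomial method. Bun and Thaler \cite{BT} and Sherstov \cite{She22} constructed Boolean functions with short one-sided certificates and approximate degree $n^{1-\delta}$. These are decision problems, whereas an equilibrium always exists. To force the equilibrium to reveal a secret, we must also lay a path to the secret, with pointers in both directions. The difficulty is to show that a polynomial cannot exploit the pointers.

Our construction splits every cell of a table into shares, puts each share at the end of a doubly linked list, shuffles the nodes, and repeats. The Key Lemma shows that each round multiplies the size of the table and the degree needed to read it by the same factor, up to a constant. Iterating a step that stores sparse data in a shuffled array is an idea of \cite{BT}, built on the symmetrization of Ambainis \cite{Amb}. Interpolation at perfect squares comes from \v{S}palek's dual polynomial for OR \cite{Spa}. What we add is the list encoding and its analysis by signed decoy lists. The passage from polynomials to protocols follows \cite{She11,SZ}.

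We then build a game that follows all levels of lists at once. Nesting path-following problems is in the spirit of the Turing closure of PPAD \cite{BJ}, and our map for a single list adapts the rotating vector field of Hirsch, Papadimitriou and Vavasis \cite{HPV}. The game combines imitation \cite{MT,BR}, generalized matching pennies \cite{DGP}, and the idea from \cite{GR} of splitting an address among the players. We play the imitation game on a metric tree, which removes the need for error-correcting codes.

\subsection*{Paper Organization}

Section 2 defines three problems and states the lower bounds. Section 3 reduces the third problem to the second and the second to the first. Section 4 proves the lower bound for the third.

\section{Three Search Problems}

Each problem has $k$ inputs $U_1,\dots,U_k$. In a \emph{quantum protocol}, Alice holds $U_1$ and Bob holds the rest. They may share entanglement, and the cost is the worst-case number of qubits exchanged. Such a protocol can simulate one among $k$ separate quantum players. In a \emph{forehead protocol}, party $h$ sees every input except $U_h$. The parties share randomness, and the cost is the worst-case number of bits broadcast. A \emph{protocol} is one of either kind. At the end, one designated party produces the output.

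We write $[n]=\{1,\dots,n\}$, $\ee_u$ for a standard unit vector, and $\|\cdot\|$ for the $\ell_1$ norm of a vector.

\subsection{Approximate Nash Equilibria}

Here $U_h:[N]^k\to[0,1]$ is the payoff table of player $h$. A profile of mixed strategies is an \emph{$\epsilon$-Nash equilibrium} if no player can gain more than $\epsilon$ by deviating. The problem ${\sf NASH}_\epsilon$ is to output a mixed strategy of player 1 that belongs to some $\epsilon$-Nash equilibrium.

\begin{theo}[Communication Complexity of Equilibria]\label{main}
For all $k\ge2$ and $\delta>0$ there are $\epsilon>0$ and, for every large $N$, a distribution over $k$-player, $N$-action games with the following property. Every quantum or forehead protocol of cost at most $N^{k-\delta}$ solves ${\sf NASH}_\epsilon$ on this distribution with probability $o(1)$. All payoffs are multiples of $\epsilon$.
\end{theo}

\subsection{Fixed Points of Signal Networks}

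A \emph{signal} over an alphabet $\Lambda$ is a vector $\alpha\ee_u\in\R^\Lambda$ with \emph{amplitude} $\alpha\in[0,1]$ and \emph{label} $u\in\Lambda$. Under the $\ell_1$ distance, the signals form a star of $|\Lambda|$ unit segments joined at $0$. Let $\mathcal S$ be the set of signals over $\Z_p$, where $p$ is a prime. We call the elements of $\Z_p$ \emph{digits}.

\begin{defi}[Signal Networks]
A network has $K$ wires, each carrying an element of $\mathcal S$. Wire $i$ is the output of a gate $F_i$, which is an $L$-Lipschitz function of at most $kq$ wires (with respect to the sum of the distances). Cycles are allowed. A point $x\in\mathcal S^K$ is an {\rm $\eta$-fixed point} if $\|x_i-F_i(x)\|\le\eta$ for all $i$.
\end{defi}

Every gate has an \emph{owner} $h\in[k]$, and its function may depend on $U_h$. The wiring and the owners are public. Gates with public functions are assigned to owner 1. The search problem is to output the value, at some $\eta$-fixed point, of a designated wire with owner 1.

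\subsection{Find-the-Secret}

Fix an integer $r\ge7$, and put $c=r+6$ and $m=2^{k+1}(r+8)$. Throughout, $p$ is a large prime, and constants in $O(\cdot)$ and $\Omega(\cdot)$ depend only on $k$ and $r$.

A \emph{table} is a string $z\in\Sigma^\theta$, where $\Sigma$ is an additive group $\Z_p^d$. Its positions are called \emph{cells}, and their indices \emph{addresses}.

\begin{defi}[List Encoding]
The random table $\Enc(z)$ has $c\theta$ {\rm head} cells, indexed by $[\theta]\times[c]$ in lexicographic order, followed by a {\rm pool} of $2cp\theta$ cells.
\begin{enumerate}
\item For each $a\in[\theta]$, independently choose shares $s_{a,1},\dots,s_{a,c}\in\Sigma$ uniformly subject to $\sum_js_{a,j}=z_a$.
\item For each $(a,j)$, create a list of $p$ nodes. Place all nodes in the pool by a uniformly random injection.
\item The cell of the $t$-th node of list $(a,j)$ holds the {\rm record} $(a,j,t,{\sf prev},{\sf next},{\sf share})$. Here {\sf prev} and {\sf next} are the addresses of the neighboring nodes, or nil at the ends. The field {\sf share} is $s_{a,j}$ if $t=p$, and nil otherwise.
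\item Head $(a,j)$ holds the address of the first node of list $(a,j)$. Unused cells are blank.
\end{enumerate}
All contents are written as strings of digits in a fixed format.
\end{defi}

For $s\in\Z_p$, let $Z_0(s)=(s,0,\dots,0)$ have $p^4$ cells, and let $Z_{i+1}(s)=\Enc(Z_i(s))$. For $i\le r$, each cell of $Z_i$ has $O(1)$ digits, and the number of cells $\theta_i=p^4(c(2p+1))^i$ satisfies
\begin{equation}\label{size}
p^{i+4}\le\theta_i\le p^{i+5}.
\end{equation}

In the problem {\sf SECRET}, we choose $s$ uniformly and write $Z_r(s)$ as a string $z$ of $n\le p^{r+6}$ digits. For each $b\in[n]$, the input $U_h$ contains a vector $u^b_h\in\Z_p^m$, and $U_1$ also contains a digit $v^b$. The inputs are uniform subject to
\begin{equation}\label{gadget}
z_b=v^b+\sum_{e=1}^m\prod_{h=1}^k u^b_{h,e}\qquad\text{for all }b\in[n].
\end{equation}
The goal is to output $s$.

\begin{theo}[Complexity of {\sf SECRET}]\label{secret}
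Every protocol of cost at most $\frac12(p/2)^r$ solves {\sf SECRET} with probability $O(1/p)$.
\end{theo}

\section{Reductions Among the Three Problems}

Put $q=\lceil(r+5)/k\rceil$.

\begin{theo}[From {\sf SECRET} to Networks]\label{toNet}
There are $K,L$ and $\eta>0$, depending only on $k$ and $r$, such that the inputs of {\sf SECRET} define a network with parameters $K,L,q$ whose designated wire is within $1/2$ of $\ee_s$ at every $\eta$-fixed point.
\end{theo}

\begin{theo}[From Networks to Games]\label{toGame}
For all $k,q,K,L$ and $\eta>0$ there are $\epsilon_0>0$ and $C_0$, independent of $p$, with the following property. Every network with these parameters defines a $k$-player game with at most $C_0p^{q+1}$ actions per player, in which the payoff of player $h$ depends only on the gates she owns. Every $\epsilon_0$-Nash equilibrium determines an $\eta$-fixed point $x$, and $x_i$ is a fixed function of the mixed strategy of the owner of gate $i$.
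\end{theo}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r$ so large that $r/(q+1)>k-\delta$. Let $p$ be the largest prime with $C_0p^{q+1}\le N$, so $p=\Omega(N^{1/(q+1)})$. Apply the two reductions to {\sf SECRET} and duplicate actions until there are $N$. Round the payoffs down to multiples of $\epsilon=\epsilon_0/2$. An $\epsilon$-Nash equilibrium of this game gives an $\epsilon_0$-Nash equilibrium of the original one, so player 1's strategy determines $s$. The $h$-th payoff table depends only on $U_h$, so the reduction needs no communication. Since $N^{k-\delta}\le\frac12(p/2)^r$ for large $N$, Theorem \ref{secret} applies.
\end{proof}

\subsection{Computing with Signals}

A \emph{bundle} of wires $\alpha_1\ee_{u_1},\dots,\alpha_d\ee_{u_d}$ represents the signal $(\min_i\alpha_i)\,\ee_{(u_1,\dots,u_d)}$ over $\Z_p^d$. More generally, for any partial function $g$ consider the map
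\begin{equation}\label{label}
(\alpha_1\ee_{u_1},\dots,\alpha_d\ee_{u_d})\ \mapsto\ (\textstyle\min_i\alpha_i)\,\ee_{g(u_1,\dots,u_d)},
\end{equation}
with value $0$ where $g$ is undefined. This map is 1-Lipschitz. That is clear for two inputs with the same labels. If their $i$-th labels differ, they are at distance at least $\alpha_i+\alpha_i'$, which bounds the distance between the outputs.

For a nonnegative vector $\mu$, define its \emph{majority}
\[
\maj(\mu)=\sum_u\min\{1,(2\mu(u)-\|\mu\|)_+\}\,\ee_u .
\]
At most one term is nonzero, so this is a signal. It is 1-Lipschitz in $\mu$. Indeed, each coefficient is 1-Lipschitz, and if $\mu,\mu'$ have different winners $u,u'$, then the two amplitudes sum to at most $\mu(u)-\mu(u')+\mu'(u')-\mu'(u)\le\|\mu-\mu'\|$.

\begin{lemm}[Three Operations]\label{ops}
Each of the following operations on bundles of $O(1)$ wires is computed exactly by an acyclic network of $O(1)$ public Lipschitz gates of fan-in at most $12$.
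\begin{description}
\item[(O1)] The map \eqref{label} on $O(1)$ bundles, if $g$ and its domain are computed by a circuit of $O(1)$ binary operations on digits. This covers extracting fields, comparisons, and arithmetic on numbers with $O(1)$ digits.
\item[(O2)] Replacing the amplitude $\alpha$ of a signal by $\varphi(\alpha,\beta)$, where $\beta$ lists the amplitudes of at most ten other signals, and $\varphi$ is a Lipschitz function into $[0,1]$ with $\varphi(0,\beta)=0$.
\item[(O3)] The majority of a sum of at most four signals.
\end{description}
The Lipschitz constants do not depend on $p$.
\end{lemm}

\begin{proof}
Represent a number $\beta\in[0,1]$ by $\beta\ee_0$. A tree of minimum gates computes the amplitude of a bundle. The gate $(\alpha\ee_u,\beta\ee_0)\mapsto\min(\alpha,\beta)\ee_u$ \emph{caps} a wire at $\beta$. Capping all wires of a bundle at its amplitude \emph{equalizes} the bundle.

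For (O1), simulate each digit operation by a gate of the form \eqref{label}. Let one more such gate vanish outside the domain of $g$. Cap the outputs at its amplitude and at the minimum input amplitude.

For (O2), equalize and apply $\varphi$ on each wire. These gates are Lipschitz because $\varphi(0,\beta)=0$.

For (O3), let $\mu=\sum_i\alpha_i\ee_{u_i}$. By (O1) we can compute $m_{ij}=\min(\alpha_i,\alpha_j)\mathbf 1[u_i=u_j]$. Since $\max_u\mu(u)=\max_i\sum_jm_{ij}$, one gate computes the amplitude $A$ of $\maj(\mu)$. Equalize the inputs, take the majority in each digit position, and cap at $A$. If $A>0$, then in each position the digit of the winning label wins with amplitude at least $A$.
\end{proof}

At an $\eta$-fixed point of a larger network, errors pass through only $O(1)$ gates of such a piece. So its output is within $O(\eta)$ of the exact operation applied to its actual inputs. For (O2) this bound is multiplied by $1+\mathrm{Lip}(\varphi)$.

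\subsection{Following One List}

Identify the nodes of a list with $1,\dots,p$, and let
\[
\mathcal F=\{\alpha\ee_t+\beta\ee_{t+1}:\ 1\le t<p,\ \ \alpha,\beta\in[0,1]\}.
\]
Define linear maps by $S\ee_t=\ee_{t+1}$ and $P\ee_t=\ee_{t-1}$, with $S\ee_p=P\ee_1=0$. For $x\in\mathcal F$, put $b_i=(1-|\,20\|x\|-i\,|)_+$ for $0\le i\le4$, and
\begin{align}
\mu(x)&=(b_2+2b_3+b_4)\,x+b_2\,Px+b_4\,Sx+\big(b_0+2(b_1+b_2)\,x(1)\big)\ee_1,\label{mu}\\
G(x)&=\maj(\mu(x)^{\rm odd})+\maj(\mu(x)^{\rm even}).\nonumber
\end{align}
The superscripts restrict a vector to odd or to even nodes. As $\|x\|$ increases, $G$ in turn erases $x$, moves it backward, amplifies it, moves it forward, and erases it again.

We have $b_2b_4=0$. If the last term of \eqref{mu} is nonzero, then $\mu$ is supported on $\{1,2\}$. So $\mu$ is always supported on three consecutive nodes, and at most one of the outer two survives in $G(x)$. Thus $G$ maps $\mathcal F$ to $\mathcal F$. Its Lipschitz constant is bounded by an absolute constant. All $b_i$ vanish when $\|x\|\ge1/4$, so $\|\mu\|\le b_0+4\|x\|(b_1+\dots+b_4)\le1$.

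\begin{lemm}[Only the End Is Stable]\label{end}
There is an absolute constant $\tau>0$ such that every $x\in\mathcal F$ with $\|G(x)-x\|\le\tau$ has $x(p)\ge\tau$.
\end{lemm}

\begin{proof}
We first show that $G(x)\ne x$ whenever $x(p)=0$. We have $G(0)=\ee_1$. Otherwise, write $x=\alpha\ee_t+\beta\ee_{t+1}$ with $\alpha>0$, and let $\sigma=20\|x\|$.

\emph{Case 1: $t=1$ and $\sigma<3$.} Here $\mu$ is supported on $\{1,2\}$, so $G(x)=\mu$. Also $b_0+\dots+b_3=1$, so $\mu(1)\ge b_0+2(b_1+b_2+b_3)\alpha\ge2\alpha$.

\emph{Case 2: $t>1$ and $\sigma\le1$.} Here $G(x)=b_0\ee_1\neq x$.

\emph{Case 3: otherwise.} The last term of \eqref{mu} vanishes, and $b_2=0$ if $t=1$. Put $A=b_2+2b_3+b_4$ and $B=b_4-b_2$. Then
\[
\mu=\begin{cases}
A\alpha\,\ee_t+(A\beta+B\alpha)\,\ee_{t+1}+B\beta\,\ee_{t+2}&\text{if }B\ge0,\\
-B\alpha\,\ee_{t-1}+(A\alpha-B\beta)\,\ee_t+A\beta\,\ee_{t+1}&\text{if }B<0.
\end{cases}
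\]
(If $t+1=p$, then $\beta=0$ and the term $\ee_{t+2}$ is absent.) In both cases $G(x)=x$ forces $A\alpha-B\beta=\alpha$ and $A\beta+B\alpha=\beta$. In complex numbers, $(A+\mathrm iB)(\alpha+\mathrm i\beta)=\alpha+\mathrm i\beta$, so $A=1$ and $B=0$. But $B=0$ only if $\sigma\le1$, $\sigma=3$ or $\sigma\ge5$, and there $A\in\{0,2\}$.

For $t\le p-2$, the residual $\|G(x)-x\|$ at $x=\alpha\ee_t+\beta\ee_{t+1}$ is thus a positive continuous function of $(\alpha,\beta)\in[0,1]^2$. This function depends only on whether $t=1$, and not on $p$. By compactness it is at least an absolute constant $\tau_0>0$. For general $x$, deleting the last coordinate gives $\tau_0\le\|G(x)-x\|+(1+\mathrm{Lip}(G))\,x(p)$. The lemma follows.
\end{proof}

\subsection{From {\sf SECRET} to Networks: Proof of Theorem \ref{toNet}}

Let $\eta$ be a sufficiently small constant. For $i=r,r-1,\dots,0$ we build a \emph{reader} $R_i$. It is a network piece with $O(1)$ gates, an input bundle and an output bundle, and it has the following property.
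\begin{quote}
\textbf{(R)} Suppose all gates of $R_i$ are satisfied within $\eta$. If its input is $\alpha\ee_a$, where $\alpha\ge1/2$ and $a$ is an address of $Z_i$, then its output is within $O(\sqrt\eta)$ of $\ee_{Z_i[a]}$.
\end{quote}
Every reader first doubles the amplitude of its input, truncating at 1. So we may assume that a signal within $O(\eta)$ of $\ee_a$ is available.

\paragraph{The reader $R_r$.} By \eqref{size}, an address has $r+5\le kq$ digits. By \eqref{gadget}, the cell $Z_r[a]$ is determined by $O(1)$ digits of each $U_h$. Each of these digits is a function of $a$, and we fetch it with one gate of the form \eqref{label} owned by $h$. Operation (O1) then evaluates \eqref{gadget}. The fetching gates are the only ones in the construction that are not public.

\paragraph{The reader $R_i$ for $i<r$.} It suffices to recover each share $s_{a,j}$, since (O1) can add the shares. Fix $j$, and identify the addresses of the nodes of list $(a,j)$ in $Z_{i+1}$ with $1,\dots,p$. A copy of $R_{i+1}$ reads head $(a,j)$. This gives the signal $\ee_1$ of the first node, within $O(\sqrt\eta)$.

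We use two bundles $X$ and $Y$ whose labels are possible addresses of $Z_{i+1}$. Define $\rho(X,Y)\in\mathcal F$ in three steps:
\begin{enumerate}
\item Replace $X$ by $0$ unless its label is an odd node of the list. Replace $Y$ by $0$ unless its label is an even node.
\item If the two nodes are not adjacent, subtract the smaller amplitude from both.
\item Add the two signals.
\end{enumerate}
The map $\rho$ is $O(1)$-Lipschitz, and $\rho(x^{\rm odd},x^{\rm even})=x$ for $x\in\mathcal F$.

For $X=\alpha\ee_u$, let $\Rec(X)=\alpha\ee_{(u,Z_{i+1}[u])}$ if $u$ is an address, and $\Rec(X)=0$ otherwise. To compute it, feed $\min(1,\alpha/\sqrt\eta)\ee_u$ to a copy of $R_{i+1}$. Then combine the output with $X$ by (O1), testing that $u$ is an address. The scaling has error $O(\sqrt\eta)$, so (R) applies whenever $\alpha\ge\sqrt\eta$ and $u$ is an address. In all other cases, both $\Rec(X)$ and the computed signal have amplitude $O(\sqrt\eta)$. So the error is always $O(\sqrt\eta)$. Compute $\Rec(Y)$ in the same way.

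A record shows whether its cell belongs to list $(a,j)$, its position in the list, and its neighbors. Hence, from $\Rec(X),\Rec(Y),\ee_a$ and $\ee_1$, operations (O1) and (O2) compute the odd and even parts of $x=\rho(X,Y)$ and of each term of \eqref{mu}. Operation (O3) then computes $G(x)^{\rm odd}$ and $G(x)^{\rm even}$. We close the cycle by letting these two output bundles be $X$ and $Y$.

If all gates are satisfied within $\eta$, then $X$ and $Y$ are within $O(\sqrt\eta)$ of $G(x)^{\rm odd}$ and $G(x)^{\rm even}$. Applying $\rho$ gives $\|x-G(x)\|=O(\sqrt\eta)$. By Lemma \ref{end}, $x(p)\ge\tau$. Since $p$ is odd, $X$ is labeled by the last node and has amplitude at least $\tau\ge\sqrt\eta$. So the reader attached to $X$ outputs the last record within $O(\sqrt\eta)$, and (O1) extracts $s_{a,j}$. This proves (R).

\medskip
The reader $R_i$ uses $3c$ copies of $R_{i+1}$ and $O(1)$ further gates. So $R_0$ has $O(1)$ gates, and they are $O(1/\sqrt\eta)$-Lipschitz. Give $R_0$ the first address as a constant input. Its output is within $O(\sqrt\eta)\le1/2$ of $\ee_s$. \qed

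\subsection{From Networks to Games: Proof of Theorem \ref{toGame}}

By adding dummy inputs, assume every gate has exactly $kq$ inputs, split into $k$ blocks of $q$. Let $\lambda$ be the reciprocal of a large integer. A \emph{grid signal} is an element of $\mathcal S$ whose amplitude is a multiple of $\lambda$. An action of player $h$ consists of
\begin{itemize}
\item an \emph{index} $i_h\in[K]$ and a \emph{guess} $g_h\in[K]$;
\item a grid signal $y_h$, her \emph{claim} for wire $i_h$;
\item $q$ grid signals, her \emph{copies} of the wires in the $h$-th block of inputs of gate $i_h$.
\end{itemize}
There are at most $K^2(2p/\lambda)^{q+1}$ actions. Number the players cyclically and put $H=2K^2(4q+6)$. The loss of player $h$ is the sum of the following terms:
\begin{enumerate}
\item $H\cdot\mathbf 1[g_{h+1}=i_h]-H\cdot\mathbf 1[g_h=i_{h-1}]$;
\item $\|y-y_{h+1}\|^2$ for each of her copies $y$ that refers to wire $i_{h+1}$;
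\item $\|y_h-y_o\|^2$, if gate $i_h$ has owner $o\ne h$ and $i_o=i_h$;
\item $\lambda\|y_h-F_{i_h}(\text{all $kq$ copies})\|^2$, if she owns gate $i_h$ and $i_1=\dots=i_k$.
\end{enumerate}
This loss depends only on her own gates. Consider a profile in which no player can lower her expected loss by more than $\lambda^2$. After rescaling losses to payoffs in $[0,1]$, this condition defines $\epsilon_0$.

\paragraph{Indices are nearly uniform.} Let $\pi$ be the distribution of $i_h$. Player $h+1$ could always guess its most likely value, so $\Pr[g_{h+1}=i_h]\ge\max_i\pi(i)-1/H$. Player $h$ could switch to the index that is guessed least often. Terms 2--4 sum to at most $4q+4$, so $\Pr[g_{h+1}=i_h]\le1/K+(4q+5)/H$. Hence $\max_i\pi(i)\le1/K+1/(2K^2)$, and therefore $\min_i\pi(i)\ge1/(2K)$.

\paragraph{Each component nearly minimizes its own term.} For random signals write $\Delta(V,T)=(\E\|V-T\|^2)^{1/2}$. This satisfies the triangle inequality. Fix a player, an index, and her claim or one of her copies under that index. In terms 2--4, this component $V$ is compared with one \emph{target} $T$, when certain players choose certain indices. That event has probability at least $(2K)^{-k}$, and we condition $V$ and $T$ on it.

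For any fixed $y\in\mathcal S$, the player could overwrite this component by the grid signal nearest to $y$. Rounding changes a squared distance by at most $4\lambda$. Overwriting a claim affects no other term of her loss. Overwriting a copy also affects term 4, by at most $4\lambda$. It follows that
\begin{equation}\label{best}
\Delta(V,T)^2\le\Delta(y,T)^2+\zeta^2\quad\text{for all }y\in\mathcal S,\qquad\text{where }\zeta^2=10(2K)^k\lambda .
\end{equation}

\paragraph{The fixed point.} Let $Y_i$ be the claim of the owner of gate $i$, conditioned on her index being $i$. Let $x_i$ minimize $\Delta(\cdot,Y_i)$ over $\mathcal S$. By Proposition \ref{variance}, the minimizer is unique and
\begin{equation}\label{var}
\Delta(y,Y_i)^2\ge\Delta(x_i,Y_i)^2+\|y-x_i\|^2\quad\text{for all }y\in\mathcal S.
\end{equation}
A component $V$ with target $Y_i$ belongs to another player, so it is independent of $Y_i$. Then \eqref{best} and \eqref{var} give $\Delta(V,x_i)\le\zeta$. This covers every other player's claim for wire $i$. If a copy $V$ has one of those claims $T$ as its target, then \eqref{best} gives $\Delta(V,T)\le\sqrt2\,\zeta$. So every copy $V$ of wire $i$ satisfies $\Delta(V,x_i)\le3\zeta$.

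The target $T_i$ of $Y_i$ is $F_i$ applied to the copies, so $\Delta(F_i(x),T_i)\le3kqL\zeta$. By \eqref{best}, $\Delta(Y_i,T_i)\le(3kqL+1)\zeta$. By \eqref{var},
\[
\|x_i-F_i(x)\|\le\Delta(F_i(x),Y_i)\le(6kqL+1)\zeta,
\]
which is at most $\eta$ for small enough $\lambda$. \qed

\section{Lower Bound for {\sf SECRET}}

A \emph{monomial} is the indicator that certain cells of a table have prescribed contents. A real function on tables has \emph{degree at most $D$} if it is a linear combination of monomials on at most $D$ cells each. Such a function is a \emph{$D$-test} if its absolute value is at most 1 on every table of the given shape, whether or not the table is a valid encoding.

\subsection{Tables with Decoy Lists}

Half of the pool of $\Enc(z)$ is empty. In the analysis we fill this space with decoys.

A \emph{configuration} $\omega$ assigns to each $a\in[\theta]$ a multiplicity $w_a\in\{1,2,\dots\}$ and shares $s_a\in\Sigma^c$. It is \emph{feasible} if $\sum_aw_a\le2\theta$. A feasible configuration defines a random table $T(\omega)$ as in $\Enc$, except that we create $w_a$ separate lists for each $(a,j)$. They all carry the tag $(a,j)$ and the share $s_{a,j}$. The head points to the first of them. Thus $\Enc(z)$ is $T(\omega)$ with all $w_a=1$ and random shares.

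The indicator that a cell is blank equals 1 minus the sum of the indicators of its other contents. So it suffices to consider monomials that prescribe no blanks. Call such a monomial $M$ \emph{possible} if $\E M(T(\omega))>0$ for some feasible $\omega$. We say that $M$ \emph{touches} $a$ once for each head $(a,\cdot)$ and each record $(a,\dots)$ that it prescribes.

\begin{lemm}[Counting Embeddings]\label{count}
For every possible monomial $M$ there are a constant $\kappa$, polynomials $Q_a$, sets $J_a\subseteq[c]$ and values $\sigma_{a,j}$ such that, for all feasible $\omega$,
\begin{equation}\label{prod}
\E M(T(\omega))=\kappa\prod_{a\in[\theta]}\phi_a(w_a,s_a),\qquad \phi_a(w,s)=Q_a(w)\prod_{j\in J_a}\mathbf 1[s_j=\sigma_{a,j}].
\end{equation}
If $M$ does not touch $a$, then $\phi_a=1$. If $M$ touches $a$ fewer than $p/2$ times, then $\deg Q_a<p/2$ and $w^{|J_a|}$ divides $Q_a(w)$.
\end{lemm}

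\begin{proof}
Say that $M$ \emph{mentions} a pool address if it prescribes that cell or a pointer to it. Because $M$ is possible, each mentioned address has a unique type $(a,j,t)$. The prescribed pointers give \emph{links}, which form partial matchings between consecutive types. A prescribed head gives a link into type $(a,j,1)$. Let $J_a$ be the set of $j$ for which $M$ prescribes a record of type $(a,j,p)$, and let $\sigma_{a,j}$ be the share in that record.

The table satisfies $M$ exactly when these shares are right and the mentioned addresses hold nodes of the right types, linked as prescribed. Write $(y)_n=y(y-1)\cdots(y-n+1)$. If $M$ mentions $n'$ addresses, then each assignment of distinct nodes to them has probability $\kappa=1/(2cp\theta)_{n'}$. This does not depend on $\omega$. It remains to count the valid assignments, separately for each $(a,j)$.

Let $n_t$ be the number of mentioned addresses of type $(a,j,t)$, and let $e_t$ of them have an incoming link. Assign nodes in the order $t=1,\dots,p$. The $e_t$ linked addresses are forced, and the others take distinct nodes among the remaining $w_a-e_t$. So the count is
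\begin{equation}\label{fall}
\prod_{t=1}^p(w_a-e_t)_{n_t-e_t}.
\end{equation}
This is also correct when some $n_t>w_a$. At the first such $t$ we have $e_t\le w_a<n_t$, so that factor vanishes. Let $Q_a$ be the product of \eqref{fall} over $j$. This proves \eqref{prod}.

Now suppose $M$ touches $a$ fewer than $p/2$ times. The degree of $Q_a$ is the number of mentioned addresses of types $(a,\cdot,\cdot)$ with no incoming link. Each is either a prescribed first node or the {\sf prev} address of a prescribed later node. So $\deg Q_a<p/2$.

Each prescribed cell gives at most two links, so fewer than $p$ links involve $a$. Let $j\in J_a$. Then some $e_t$ is zero; take the largest such $t$. We have $n_t\ge1$, because either $t=p$ or $e_{t+1}\ge1$. Hence \eqref{fall} has the factor $(w_a)_{n_t}$, which is divisible by $w_a$. Each $j\in J_a$ contributes one such factor.
\end{proof}

\subsection{Degree Reduction and a Key Lemma}

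A monomial learns something about $z_a$ only if it sees all $c$ shares. If it does so without following the lists, then Lemma \ref{count} gives its expectation a factor $w_a^c$. We can therefore cancel what it learns with decoys of very small signed weight.

\begin{lemm}[Key Lemma]\label{key}
Suppose $Dp^3\le\theta$, and let $F$ be a $D$-test on tables of the shape of $\Enc(z)$, $z\in\Sigma^\theta$. Then there is a function $F'$ on $\Sigma^\theta$ of degree at most $2D/p$ such that, for all $z$,
\[
|\E F(\Enc(z))-F'(z)|\le(1+8p^{-c})^\theta-1.
\]
\end{lemm}

\begin{proof}
Expand $F$ into monomials that prescribe no blanks, and discard those that are not possible. Replacing each remaining monomial by the right side of \eqref{prod} gives a function $\Phi$ on \emph{all} configurations. For feasible $\omega$ we have $\Phi(\omega)=\E F(T(\omega))$, so $|\Phi(\omega)|\le1$.

Let $\pi_{w,y}$ be the distribution of $(w,s)$, where $w$ is fixed and $s\in\Sigma^c$ is uniform with sum $y$. With the coefficients $\gamma_i$ of Proposition \ref{interp}, define the signed measure
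\[
\nu_y=\sum_{i=1}^p\gamma_i\,(\pi_{pi^2,\,y}-\pi_{pi^2,\,0}).
\]
It has total mass zero and $\ell_1$ norm at most $8p^{-c}$. Its support has multiplicities at most $p^3$. Define
\[
F'(z)=\int\Phi\ d\bigotimes_{a\in[\theta]}(\pi_{1,z_a}-\nu_{z_a}).
\]

\emph{Degree.} A monomial contributes to $F'$ a multiple of $\prod_a\psi_a(z_a)$, where $\psi_a(y)=\int\phi_a\,d(\pi_{1,y}-\nu_y)$. Suppose it touches $a$ fewer than $p/2$ times. Let $\chi(y)$ be the probability that a uniform sharing of $y$ has $s_j=\sigma_{a,j}$ for all $j\in J_a$. Then
\[
\psi_a(y)=\chi(y)Q_a(1)-(\chi(y)-\chi(0))\sum_i\gamma_iQ_a(pi^2).
\]
If $|J_a|<c$, then $\chi$ is constant, because any $c-1$ shares are uniform. If $|J_a|=c$, then $w^c$ divides $Q_a$, and the sum equals $Q_a(1)$ by Proposition \ref{interp}. In both cases $\psi_a(y)=\chi(0)Q_a(1)$ does not depend on $y$. At most $2D/p$ indices $a$ are touched $p/2$ or more times. So $F'$ has degree at most $2D/p$.

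\emph{Error.} Expand the product measure:
\[
F'(z)=\sum_{A\subseteq[\theta]}(-1)^{|A|}\int\Phi\ d\Big(\bigotimes_{a\in A}\nu_{z_a}\otimes\bigotimes_{a\notin A}\pi_{1,z_a}\Big).
\]
The term $A=\emptyset$ is $\E F(\Enc(z))$. If $|A|>D$, then each monomial leaves some $a\in A$ untouched. Since $\nu_{z_a}$ has mass zero, the term vanishes. If $|A|\le D$, then every configuration in the support has $\sum_aw_a\le\theta+Dp^3\le2\theta$ and is feasible. So the term is at most $(8p^{-c})^{|A|}$ in absolute value. Summing over $A\ne\emptyset$ gives the bound.
\end{proof}

The table $Z_r$ has $O(p^{r+4})$ cells. The next theorem shows that it hides $s$ from degree $\Omega(p^r)$.

\begin{theo}[Hiding from Polynomials]\label{hide}
If $F$ is a $\frac12(p/2)^r$-test, then $|\E F(Z_r(s))-\E F(Z_r(0))|=O(p^{-2})$ for all $s\in\Z_p$.
\end{theo}

\begin{proof}
Put $D_i=\frac12(p/2)^i$. For $i<r$, \eqref{size} gives $D_{i+1}p^3\le\theta_i\le p^{c-2}$. So Lemma \ref{key} turns a $D_{i+1}$-test on level $i+1$ into a function of degree at most $D_i$ on level $i$, with pointwise error $O(p^{-2})$. Dividing by $1+O(p^{-2})$ makes that function a $D_i$-test. After $r$ steps, $\E F(Z_r(s))$ is within $O(p^{-2})$ of a function of $Z_0(s)$ of degree at most $D_0<1$, which is a constant.
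\end{proof}

\subsection{The Communication Complexity of {\sf SECRET}}

We use two published facts. Consider a protocol of cost $C$ after which one party announces a bit. Let $A(U_1,\dots,U_k)$ be the probability that this bit is 1.

\begin{description}
\item[(Q)] \cite{LS,She11} For a quantum protocol, with or without entanglement, view $A$ as a matrix indexed by Alice's inputs $\mathcal X$ and Bob's inputs $\mathcal Y$. Its trace norm is at most $4^{C+1}\sqrt{|\mathcal X||\mathcal Y|}$.
\item[(F)] \cite{BNS,VW} For a forehead protocol, uniform inputs, and any complex function $\Psi$ of modulus 1, we have $|\E[A\Psi]|\le2^{C+1}R(\Psi)^{1/2^k}$. Here $R(\Psi)$ is the expectation, over independent uniform $U_h^0,U_h^1$, of $\prod_{\beta\in\{0,1\}^k}\Psi(U_1^{\beta_1},\dots,U_k^{\beta_k})$, with the factors of odd $|\beta|$ conjugated.
\end{description}

\begin{proof}[Proof of Theorem \ref{secret}]
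Let $D=\frac12(p/2)^r$, and take a protocol of cost $C\le D$. Fix $s\in\Z_p$, and let $A$ be the probability that the protocol outputs $s$. For \emph{every} $z\in\Z_p^n$, let $F_s(z)\in[0,1]$ be the average of $A$ over the inputs that satisfy \eqref{gadget}.

Uniform inputs give a uniform $z$. So the Fourier coefficients of $F_s$ are $\hat F_s(\xi)=\E[A\Psi_\xi]$, where $\Psi_\xi=\exp(-2\pi\mathrm i\,\xi\cdot z/p)$. Let $|\xi|$ be the number of nonzero entries of $\xi\in\Z_p^n$. We claim that
\begin{equation}\label{fourier}
|\hat F_s(\xi)|\le4^{C+1}(k/p)^{m|\xi|/2^k}\le4^{C+1}p^{-(r+8)|\xi|}.
\end{equation}
The second inequality holds for $p\ge k^2$. For the first, note that a product of $k-1$ uniform digits takes any given value with probability at most $k/p$.

In the quantum case, $\Psi_\xi$ is a tensor product of one matrix for each $b\in[n]$. Suppose $\xi_b\ne0$. Two columns of that matrix are equal if they give the same vector $(\prod_{h\ge2}u^b_{h,e})_{e\le m}$, and are orthogonal otherwise. So its spectral norm, divided by the square root of its number of entries, is at most $(k/p)^{m/2}$. For $\xi_b=0$ this ratio is 1. Now (Q) and the duality of the trace and spectral norms give \eqref{fourier}.

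In the forehead case, the alternating sum of \eqref{gadget} over $\beta\in\{0,1\}^k$ is $\sum_e\prod_hd^b_{h,e}$, where the differences $d^b_{h,e}$ are independent and uniform. The digit $v^b$ cancels because $k\ge2$. Averaging over the $d^b_{1,e}$ first gives $R(\Psi_\xi)\le(k/p)^{m|\xi|}$, and (F) gives \eqref{fourier}.

At most $(np)^j\le p^{(r+7)j}$ vectors $\xi$ have $|\xi|=j$. So deleting all terms with $|\xi|>D$ changes $F_s$ pointwise by at most
\[
4^{C+1}\sum_{j>D}p^{-j}\le8\,(4/p)^D=O(p^{-2}).
\]
What remains is real, and each of its terms depends on at most $D$ cells. After division by $1+O(p^{-2})$ it is a $D$-test. By Theorem \ref{hide}, the success probability of the protocol is
\[
\frac1p\sum_s\E F_s(Z_r(s))\le\frac1p\sum_s\E F_s(Z_r(0))+O(p^{-2})\le\frac1p+O(p^{-2}).\qedhere
\]
\end{proof}

\section{A Conjecture}

Our game tests each of its $K$ gates with probability $K^{-\Theta(1)}$, and $K$ grows with the depth of the encoding. This is why $\epsilon$ depends on $\delta$. We expect that the dependence can be removed.

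\begin{conj}[Fixed Accuracy]
There is an absolute constant $\epsilon>0$ such that finding an $\epsilon$-Nash equilibrium of an $N\times N$ game requires $N^{2-o(1)}$ qubits of communication.
\end{conj}

\appendix
\section{Two Inequalities}

The first is the variance inequality for spaces of nonpositive curvature \cite{Stu}, in the case of a star.

\begin{prop}\label{variance}
Let $T$ be a random signal, let $f(y)=\E\|y-T\|^2$, and let $x$ minimize $f$ over $\mathcal S$. Then $f(y)\ge f(x)+\|y-x\|^2$ for all $y\in\mathcal S$.
\end{prop}

\begin{proof}
Let $x(t)$ be the unit-speed path in the star from $x$ to $y$. For each value of $T$ there are $t_0$ and $d\ge0$ with $\|x(t)-T\|=|t-t_0|+d$. So $\|x(t)-T\|^2-t^2$ is convex in $t$, and so is $f(x(t))-t^2$. The latter has nonnegative right derivative at $0$, because $x$ minimizes $f$. Hence it is nondecreasing.
\end{proof}

\begin{prop}\label{interp}
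There are reals $\gamma_1,\dots,\gamma_p$ with $\sum_i|\gamma_i|\le4p^{-c}$ such that $Q(1)=\sum_i\gamma_iQ(pi^2)$ for every polynomial $Q(w)$ of degree less than $p$ that is divisible by $w^c$.
\end{prop}

\begin{proof}
Lagrange interpolation of $Q(w)/w^c$ at the points $pi^2$ gives the identity with
\[
\gamma_i=(pi^2)^{-c}\prod_{j\in[p],\,j\ne i}\frac{1-pj^2}{pi^2-pj^2}.
\]
The absolute value of the product is at most
\[
\prod_{j\ne i}\frac{j^2}{|j^2-i^2|}=\frac{2\,(p!)^2}{(p-i)!\,(p+i)!}\le2 .
\]
Finally, $\sum_ii^{-2c}\le2$.
\end{proof}

\end{document}
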